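\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Ball}{Ball}
\DeclareMathOperator{\cat}{cat}
\DeclareMathOperator{\im}{im}

\begin{document}

\title[Ball coverings and critical points]{Ball coverings and critical points in manifolds with free fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare two classical invariants of a closed smooth manifold: the least number of balls needed to cover it, and the least number of critical points of a smooth function on it. The first never exceeds the second. We show that they can differ. In every dimension $n\geq 8$ divisible by four, we construct manifolds that are covered by three balls, but on which every smooth function has at least four critical points. No tameness is assumed of the critical points. The obstruction comes from the intersection form of the universal cover.
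\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The problem of minimizing the number of critical points of a function goes back to Lusternik and Schnirelmann, who bounded this number from below using coverings by contractible sets. In 1968, Takens took up the opposite direction and showed how to build functions with few critical points out of decompositions of a manifold~\cite{Takens}. Coverings by balls sit between these two points of view.

Let $M$ be a closed, connected, smooth $n$--manifold. We consider the following invariants.
\begin{enumerate}
\item The \emph{category} $\cat(M)$ is one less than the least number of open sets, each contractible in $M$, that cover $M$.
\item The \emph{ball number} $\Ball(M)$ is the least number of smoothly embedded closed $n$--balls whose interiors cover $M$.
\item $\Crit(M)$ is the least number of critical points of a smooth function $M\to\R$. The critical points may be arbitrarily degenerate.
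\end{enumerate}
They are related by the inequalities
\[\cat(M)+1\leq \Ball(M)\leq \Crit(M)\leq n+1.\]
See~\cite{CLOT} for a detailed account.

\subsection{Ball coverings versus critical points}

In many cases $\Ball(M)$ and $\Crit(M)$ are known to agree. In dimension three, this follows from the work of Takens~\cite{Takens} and of G\'omez-Larra\~naga and Gonz\'alez-Acu\~na~\cite{GG}, together with the Poincar\'e Conjecture. In higher dimensions, Singhof proved that $\Ball(M)=\cat(M)+1$ when the category is large relative to the dimension and connectivity~\cite{Singhof}, and Cornea related degenerate critical points to cone decompositions~\cite{Cornea}. More recently, Sadykov and Trunov considered functions whose critical points satisfy a tameness condition. In dimensions at least six, they identified the least number of critical points of such a function with the least number of balls in a \emph{filling} of $M$, which is a type of decomposition into pieces with disjoint interiors~\cite{ST}.

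To our knowledge, it has remained open whether $\Ball(M)=\Crit(M)$ for every closed manifold. Our main result is that the answer is no.

\begin{theorem}\label{thm:main}
For every $n\geq 8$ divisible by four, there are infinitely many homotopy types of closed, connected, oriented, smooth $n$--manifolds $M$ such that
\[\Ball(M)=3\qquad\text{and}\qquad\Crit(M)\geq 4.\]
\end{theorem}

By the theorem of Sadykov and Trunov, these manifolds admit no filling by three balls, either. Thus, the overlaps in a covering by balls cannot always be removed.

The manifolds in Theorem~\ref{thm:main} have free fundamental group. This is forced: Dranishnikov, Katz, and Rudyak showed that a closed manifold of category two and dimension at least three has free fundamental group~\cite{DKR}.

\subsection{Functions with three critical points}

Suppose that $M$ is oriented of dimension $2m$, with fundamental group $\pi$ and universal cover $\wt M$. The group $H_m(\wt M)$ carries an action of $\pi$ and a $\pi$--invariant intersection form with values in $\Z$. Given any abelian group $L$ with these two structures, we say that $L$ is \emph{induced} from a subgroup $G\subset\pi$ if there is a subgroup $L_0\subset L$ such that
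\begin{enumerate}
\item $L_0$ is $G$--invariant;
\item the $\pi$--translates of $L_0$ generate $L$; and
\item $hL_0$ is orthogonal to $L_0$ whenever $h\notin G$.
\end{enumerate}
Of course, $L$ is always induced from $\pi$. We show that a function with three critical points allows us to take $G$ to be small.

\begin{theorem}\label{thm:obstruction}
Let $M$ be a closed, connected, oriented, smooth manifold of dimension $2m\geq 4$, with $H_m(M)\cong\Z^r$ and $r\geq 1$. If $\Crit(M)\leq 3$, then $H_m(\wt M)$ is induced from a subgroup generated by at most $r-1$ elements whose classes in $H_1(M)$ are linearly independent.
\end{theorem}

An isolated critical point of a smooth function need not look like a cone, and the proof uses no local model.

\subsection{Coverings by three balls}

In contrast, the intersection form places no restriction on coverings.

\begin{theorem}\label{thm:cover}
Let $M$ be a closed, connected, smooth manifold of dimension $2m\geq 6$. If $\pi_1(M)$ is free and $\wt M$ is $(m-1)$--connected, then $\Ball(M)\leq 3$.
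\end{theorem}

The proof follows the classical method of splitting a triangulation into low-dimensional subcomplexes and engulfing each in a ball; compare~\cite{PWZ,Singhof}. We arrange, in addition, that the subcomplexes carry no fundamental group. For related bounds on the category, see~\cite{DKR,Dranishnikov}.

\subsection{Definite forms over free groups}

It remains to find manifolds that satisfy the hypotheses of Theorem~\ref{thm:cover} but not the conclusion of Theorem~\ref{thm:obstruction}. The closest precedent is due to Hambleton and Teichner, who used a definite form over $\Z[\Z]$ that is not extended from $\Z$ to produce a topological four-manifold with infinite cyclic fundamental group and no $S^1\times S^3$ summand~\cite{HT}. We borrow from them the idea of exploiting definiteness. We construct an even form of this kind, and we then replace the generator of $\Z$ by a product of many commutators in a free group. The rank of the form stays fixed, while the subgroups allowed by Theorem~\ref{thm:obstruction} become too small to contain a conjugate of this word.

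We do not determine the exact value of $\Crit(M)$ for our examples, and our method leaves the following questions open.

\begin{question}
Is $\Ball(M)=\Crit(M)$ for every closed, simply-connected manifold?
\end{question}

\begin{question}
Is $\Ball(M)=\Crit(M)$ for every closed, smooth four-manifold?
\end{question}

Note that Theorem~\ref{thm:obstruction} does hold in dimension four. The difficulty there is to realize a suitable form smoothly; for example, the manifold of Hambleton and Teichner is not smoothable~\cite{FHMT}.

\subsection*{Organization}

In Section~\ref{sec:lattices}, we construct the forms and study the subgroups from which they can be induced. In Section~\ref{sec:three}, we analyze the gradient flow of a function with three critical points, proving Theorem~\ref{thm:obstruction}. In Section~\ref{sec:cover}, we prove Theorem~\ref{thm:cover}. These three sections are independent of one another. In Section~\ref{sec:examples}, we realize the forms by smooth manifolds and deduce Theorem~\ref{thm:main}. Homology is singular homology with integer coefficients unless stated otherwise.

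\section{Lattices over group rings}\label{sec:lattices}

In this section, we associate an even, positive definite, nonsingular form to an element $w$ of infinite order in a group $\pi$. We use an equivariant version of the usual passage from binary codes to lattices, known as Construction~A~\cite{CS}.

\subsection{A self-dual code}

We regard $\Z[\pi]^d$ and $\F_2[\pi]^d$ as the groups of finitely supported functions on $\pi\times\{1,\dots,d\}$, with $\pi$ acting on the left. For $s\in\pi\times\{1,\dots,d\}$, let $e_s$ be the corresponding basis vector, and abbreviate $e_{(1,i)}$ to $e_i$. We write $x\cdot y$ for the dot product in this basis. The \emph{weight} $|x|$ of $x\in\F_2[\pi]^d$ is the cardinality of its support.

Define automorphisms $H$, $D_1$, and $D_2$ of the left module $\F_2[\pi]^4$ as follows. The map $H$ replaces each of the four coordinates by the sum of the other three, so $H^2=1$. The map $D_i$ multiplies the $i^{\text{th}}$ coordinate on the right by $w$. Set
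\[\Theta=HD_2HD_1H\qquad\text{and}\qquad C=\{(x,\Theta x):x\in\F_2[\pi]^4\}\subset\F_2[\pi]^8.\]
Applying the five factors of $\Theta$ to $e_2$ in turn gives
\[(1,0,1,1),\quad (w,0,1,1),\quad (0,w,1+w,1+w),\quad (0,w^2,1+w,1+w),\]
and finally
\begin{equation}\label{eq:theta}
\Theta e_2=(w^2,\ 0,\ 1+w+w^2,\ 1+w+w^2).
\end{equation}

\begin{lemma}\label{lem:code}
Every element of $C$ has weight divisible by four, and $C^\perp=C$.
\end{lemma}

\begin{proof}
The map $H$ acts separately on the four entries indexed by each element of $\pi$. It sends quadruples of weight $0,1,2,3,4$ to quadruples of weight $0,3,2,1,4$, respectively. Thus, $|Hx|\equiv-|x|\pmod 4$. Since the $D_i$ preserve weight, $|\Theta x|\equiv-|x|\pmod 4$, which is the first claim.

For $c,c'\in C$, the integer $|c|+|c'|-|c+c'|$ is twice the size of the common support of $c$ and $c'$. Hence $c\cdot c'=0$, and $C\subset C^\perp$. Conversely, if $(x,y)\in C^\perp$, then $(0,y+\Theta x)\in C^\perp$. Because $\Theta$ is onto, this gives $y=\Theta x$.
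\end{proof}

\subsection{The lattice $L_w$}

Define
\[L_w=\{z\in\Z[\pi]^8: z\bmod 2\in C\},\qquad \langle z,z'\rangle=\tfrac12\, z\cdot z'.\]
This form is $\pi$--invariant and positive definite. By Lemma~\ref{lem:code}, it is integer-valued and even. The associated Hermitian form is $\lambda(z,z')=\sum_{g\in\pi}\langle z,gz'\rangle g$.

\begin{proposition}\label{prop:lattice}
The module $L_w$ is free of rank eight over $\Z[\pi]$, and $\lambda$ is nonsingular. There is a matrix $\Lambda(t)$ over $\Z[t^{\pm1}]$, independent of $\pi$ and $w$, such that $\Lambda(w)$ is a Gram matrix for $\lambda$.
\end{proposition}

\begin{proof}
Let $\widehat\Theta$ be the endomorphism of $\Z[\pi]^4$ defined by the same formulas as $\Theta$. The vectors $(e_i,\widehat\Theta e_i)$ and $(0,2e_i)$, for $1\leq i\leq 4$, form a basis of $L_w$. Their coordinates are fixed polynomials in $w$, which gives the last claim.

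Nonsingularity means the following: if $\varphi\colon L_w\to\Z$ is a homomorphism such that, for each $z$, we have $\varphi(gz)=0$ for all but finitely many $g$, then $\varphi=\langle y,-\rangle$ for a unique $y\in L_w$. Given such a $\varphi$, put $y=\sum_s\varphi(2e_s)e_s$, which is a finite sum. Then $\varphi(z)=\frac12\varphi(2z)=\frac12\,y\cdot z$ for all $z\in L_w$. Since these values are integers, $y\bmod 2$ lies in $C^\perp=C$, so $y\in L_w$. Uniqueness follows from definiteness.
\end{proof}

\begin{remark}
If we set $w=1$ and take $\pi$ to be trivial, then $C$ is the extended Hamming code. Thus, $\Lambda(1)$ is the $E_8$ form.
\end{remark}

The next proposition says that the lattice remembers $w$. It is in the spirit of Eichler's theorem on the unique orthogonal decomposition of definite lattices~\cite{MH}, but we give a direct proof.

\begin{proposition}\label{prop:remember}
Let $L$ be the orthogonal sum of $N\geq 1$ copies of $L_w$. If $L$ is induced from $G\subset\pi$, then $G$ contains a conjugate of $w$.
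\end{proposition}

\begin{proof}
We view $L$ as a subgroup of $\Z[\pi]^{8N}$. By hypothesis, $L$ is generated by pairwise orthogonal subgroups $gL_0$, indexed by the cosets $gG\in\pi/G$. Since the form is definite, their sum is direct.

Each vector $2e_s$ lies in $L$ and has square two, while every nonzero vector of $L$ has square at least two. Therefore, $2e_s$ lies in exactly one summand. Let $c(s)\in\pi/G$ be the index of that summand. Note that $c(hs)=h\,c(s)$ for all $h\in\pi$. A vector in $gL_0$ is orthogonal to $2e_s$ whenever $c(s)\neq gG$, so it is supported on $c^{-1}(gG)$. It follows that the components of a vector $z\in L$ are its restrictions to the fibers of $c$. In particular, each of these restrictions lies in $L$.

Now let $z$ be the vector in the first copy of $L_w$ that has entries in $\{0,1\}$ and reduces to $(e_2,\Theta e_2)$. Let $z'$ be its restriction to the fiber of $c$ containing $(1,2)$. Modulo two, $z'$ is an element of $C$ whose first four coordinates are $e_2$, so it equals $(e_2,\Theta e_2)$. Hence $c$ is constant on the support of $z$. By~\eqref{eq:theta}, this support contains both $(1,7)$ and $(w,7)$. Writing $c(1,7)=gG$, we find that $wgG=gG$, so $g^{-1}wg\in G$.
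\end{proof}

We will apply this to the following word.

\begin{lemma}\label{lem:word}
Let $\pi$ be free on $a_1,b_1,\dots,a_k,b_k$, and let $w=[a_1,b_1]\cdots[a_k,b_k]$. Suppose that $\gamma_1,\dots,\gamma_s\in\pi$ have linearly independent classes in $H_1(\pi)$ and generate a subgroup $G$ containing a conjugate of $w$. Then $s\geq 2k$.
\end{lemma}

\begin{proof}
Write the conjugate $w'$ as a word in the $\gamma_i$. Since $w'$ is null-homologous and the classes $[\gamma_i]$ are independent, every exponent sum is zero. Thus, $w'\in[G,G]$.

Consider the standard conjugation-invariant homomorphism $[\pi,\pi]\to\bigwedge^2H_1(\pi;\Q)$, which sends $[x,y]$ to $[x]\wedge[y]$. It sends $w'$ to $\omega=\sum[a_i]\wedge[b_i]$, and it sends $[G,G]$ into $\bigwedge^2E$, where $E$ is the span of the $[\gamma_i]$. As $\omega^k\neq 0$, we have $\dim E\geq 2k$.
\end{proof}

\section{Functions with three critical points}\label{sec:three}

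In this section, we prove Theorem~\ref{thm:obstruction}. Throughout, $M$ is as in that theorem, and $f\colon M\to\R$ is a smooth function with at most three critical points.

\subsection{The gradient flow}

Fix a Riemannian metric, and let $\phi_t$ be the flow of $-\nabla f$. Since the critical set is finite, every orbit converges to a critical point as $t\to\infty$. Let $a$ and $b$ be points where $f$ attains its minimum and maximum, respectively, and put $M^\circ=M\setminus\{b\}$. No orbit in $M^\circ$ converges to $b$. Note that $H_j(M^\circ)=H_j(M)$ for $j\leq m$, and similarly for the universal covers.

Let $U$ be the set of points whose orbits converge to $a$. Since $a$ is an isolated critical point, it is a strict local minimum. For any sufficiently small closed ball $Q$ about $a$, the set $\{x\in Q: f(x)<\min_{\partial Q}f\}$ is therefore a forward-invariant open neighborhood of $a$ contained in $U$. It follows that $U$ is open and that the flow carries each compact subset of $U$ into any given neighborhood of $a$. In particular, $U$ is simply-connected and acyclic.

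Because $H_m(M)\neq 0$, we have $U\neq M^\circ$. So there is a third critical point $p$, and every orbit in $M^\circ\setminus U$ converges to $p$. Choose an open ball $A\subset U$ about $a$ and a small open ball $B$ about $p$, with $\overline B$ disjoint from $A\cup\{b\}$.

\begin{lemma}\label{lem:flow}
There is an open ball $B'\subset B$ about $p$ with the following properties.
\begin{enumerate}
\item Every orbit segment with both endpoints in $B'$ is contained in $B$.
\item $\phi_t(U\cup B')\subset U\cup B$ for all $t\geq 0$.
\item If $K\subset M^\circ$ is compact, then $\phi_t(K)\subset U\cup B'$ for all large $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a closed ball $B_1\subset B$ about $p$. The gradient is bounded away from zero on $\overline B\setminus B_1$. Hence there is an $\epsilon>0$ such that $f$ drops by at least $\epsilon$ along any orbit segment that starts in $B_1$ and leaves $B$. Property~(1) holds for any ball $B'\subset B_1$ about $p$ on which $f$ varies by less than $\epsilon$.

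The set $U$ is invariant. The orbit of a point of $B'\setminus U$ converges to $p$, so it stays in $B$ by~(1). This gives~(2).

Repeating the argument with $B'$ in place of $B$, we obtain a ball $B''$ about $p$ such that $\phi_t(U\cup B'')\subset U\cup B'$ for all $t\geq 0$. Every orbit in $M^\circ$ enters the open set $U\cup B''$, so~(3) follows by compactness.
\end{proof}

Write $X=U\cup B$ and $X'=U\cup B'$, and let $\wt X'$ be the preimage of $X'$ in $\wt M$. Neither $X$ nor $X'$ need have the homology of $M^\circ$. However, we can recover this homology from the inclusion of one in the other.

\begin{lemma}\label{lem:image}
For every $j$, inclusion induces an isomorphism
\[\im\big(H_j(X')\to H_j(X)\big)\longrightarrow H_j(M^\circ).\]
Moreover, $H_m(\wt X')\to H_m(\wt M)$ is onto.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:flow}(3), the flow carries any cycle in $M^\circ$ into $X'$. The lifted flow does the same in the universal cover. This gives both surjectivity statements.

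Suppose that a cycle $z$ in $X'$ bounds a chain $c$ in $M^\circ$. For large $t$, the cycle $\phi_t(z)$ bounds $\phi_t(c)$ in $X'$. By Lemma~\ref{lem:flow}(2), $z$ and $\phi_t(z)$ are homologous in $X$. Thus, $z$ bounds in $X$.
\end{proof}

\subsection{The subgroup}

Let $\pi$ act on $\wt M$ by deck transformations. Fix lifts $\wt A\subset\wt U$ of $A\subset U$ and $\wt B'\subset\wt B$ of $B'\subset B$. For $g\in\pi$, set
\[V_g=\wt U\cap g\wt B\qquad\text{and}\qquad V'_g=\wt U\cap g\wt B'.\]
The covering projection identifies $U\cap B$ with the disjoint union of the open sets $V_g$, and it identifies $U\cap B'$ with the disjoint union of the $V'_g$.

Since $U$, $B$, and $B'$ are acyclic, the Mayer--Vietoris sequence gives compatible isomorphisms
\[H_j(X)\cong\wt H_{j-1}(U\cap B)\qquad\text{and}\qquad H_j(X')\cong\wt H_{j-1}(U\cap B')\]
for $j\geq 1$. Taking $j=m$ and applying Lemma~\ref{lem:image}, we obtain
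\[\Z^r\cong H_m(M)\cong\bigoplus_{g\in\pi}I_g,\qquad\text{where}\quad I_g=\im\big(H_{m-1}(V'_g)\to H_{m-1}(V_g)\big).\]
Let $T=\{g_0,\dots,g_s\}$ be the set of $g$ for which $I_g\neq 0$. It is nonempty, and $s\leq r-1$. Put $\gamma_i=g_ig_0^{-1}$, and let $G$ be the subgroup generated by $\gamma_1,\dots,\gamma_s$. Note that $G$ contains $g_ig_j^{-1}$ for all $i$ and $j$.

\begin{lemma}\label{lem:independent}
The classes of $\gamma_1,\dots,\gamma_s$ in $H_1(M)$ are linearly independent.
\end{lemma}

\begin{proof}
Choose points $\wt v_i\in V'_{g_i}$, with images $v_i\in U\cap B'$. Let $\ell_i$ be a loop that runs from $v_0$ to $v_i$ in $U$ and returns in $B'$. Its lift starting at $\wt v_0\in g_0\wt B'$ ends at the lift of $v_0$ in $g_i\wt B'$, which is $\gamma_i\wt v_0$. So $\ell_i$ represents the class of $\gamma_i$.

Suppose that $\sum n_i[\ell_i]=0$ in $H_1(M)$. By Lemma~\ref{lem:image}, the same relation holds in $H_1(X)$. Applying the Mayer--Vietoris boundary map gives $\sum n_i([v_i]-[v_0])=0$ in $H_0(U\cap B)$. The points $v_0,\dots,v_s$ lie in distinct components of $U\cap B$, so every $n_i$ is zero.
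\end{proof}

\subsection{Intersection numbers}

Let $z$ be an $(m-1)$--cycle in $V'_g$. It bounds a chain $c$ in $\wt U$ and a chain $c'$ in $g\wt B'$. Let $\widehat z\in H_m(\wt M)$ be the class of $c-c'$. By acyclicity, this class does not depend on the choice of chains.

\begin{lemma}\label{lem:generate}
The group $H_m(\wt M)$ is generated by the $\pi$--translates of the classes $\widehat z$, where $z$ is a cycle in $V'_g$ for some $g\in T$.
\end{lemma}

\begin{proof}
The space $\wt X'$ is the union of the open sets $\bigsqcup_h h\wt U$ and $\bigsqcup_h h\wt B'$, whose intersection is $\bigsqcup_{h,g}hV'_g$. By the Mayer--Vietoris sequence and Lemma~\ref{lem:image}, the translates of the classes $\widehat z$ generate $H_m(\wt M)$ as $g$ ranges over all of $\pi$. If $g\notin T$, then $z$ bounds in $V_g=\wt U\cap g\wt B$. Since $\wt U$ and $g\wt B$ are acyclic, $\widehat z=0$ in this case.
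\end{proof}

\begin{lemma}\label{lem:disjoint}
Let $z$ and $z'$ be $(m-1)$--cycles in $V'_g$ and $V'_{g'}$, respectively. If $\widehat z$ and $h\widehat{z'}$ have nonzero intersection number, then $h=1$ or $h=g(g')^{-1}$.
\end{lemma}

\begin{proof}
Let $E_g\subset\wt U$ be the union of $\wt A$ and the forward orbits of the points of $V'_g$ under the lifted flow. We may take the chain $c$ bounded by $z$ to lie in $E_g$: follow $z$ along the flow until it is inside $\wt A$, and fill it there. Thus, $\widehat z$ is represented by a cycle in $P_g=E_g\cup g\wt B'$.

We claim that $g\wt B'$ is the only translate of $\wt B'$ that $E_g$ can meet. The set $\wt A$ meets none of them. An orbit segment from $g\wt B'$ to $u\wt B'$ projects into $B$ by Lemma~\ref{lem:flow}(1). It therefore stays in $g\wt B$, which forces $u=g$.

Now suppose that $P_g$ meets $hP_{g'}$. If $E_g$ meets $hE_{g'}$, then $\wt U$ meets $h\wt U$, so $h=1$. Otherwise, either $E_g$ meets $hg'\wt B'$, or $g\wt B'$ meets $hE_{g'}$, or $g\wt B'$ meets $hg'\wt B'$. In each of these cases, $hg'=g$.
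\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:obstruction}]
Let $L_0$ be the subgroup generated by the $G$--translates of the classes $\widehat z$ in Lemma~\ref{lem:generate}. It is $G$--invariant, and its $\pi$--translates generate $H_m(\wt M)$. By Lemma~\ref{lem:disjoint}, $hL_0$ is orthogonal to $L_0$ for $h\notin G$. Hence $H_m(\wt M)$ is induced from $G$, which has the required generators by Lemma~\ref{lem:independent}.
\end{proof}

\section{Coverings by three balls}\label{sec:cover}

In this section, we prove Theorem~\ref{thm:cover}. We give smooth manifolds the PL structures determined by smooth triangulations. We begin with a standard engulfing lemma.

\begin{lemma}\label{lem:engulf}
Let $M$ be a closed, connected, smooth manifold of dimension $2m\geq 6$. Let $K\subset M$ be a compact subpolyhedron of dimension at most $m-1$ whose inclusion is null-homotopic. Then any regular neighborhood of $K$ lies in the interior of a smoothly embedded closed ball.
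\end{lemma}

\begin{proof}
By general position, $K$ has a PL embedding in the interior of a PL $2m$--ball in $M$. This embedding is homotopic to the inclusion. Homotopic PL embeddings of a compact $q$--dimensional polyhedron in a manifold of dimension at least $2q+2$ are ambient isotopic~\cite[Chapter~5]{RS}. Hence $K$ itself lies in the interior of a PL ball, and so does a small regular neighborhood of $K$. By the uniqueness of regular neighborhoods up to ambient isotopy~\cite[Chapter~3]{RS}, every regular neighborhood of $K$ lies in the interior $O$ of some PL ball.

The open set $O\subset M$ is a smooth manifold homeomorphic to $\R^{2m}$. Since $2m\geq 5$, it is diffeomorphic to $\R^{2m}$~\cite{Stallings}. Each compact subset of $O$ therefore lies in the interior of a smooth closed ball.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Choose a map from $M$ to a wedge of circles that induces an isomorphism of fundamental groups. Mark three points on each circle, away from the wedge point, and label them $1$, $2$, and $3$. We may assume that the map is smooth near the preimages of the marked points and transverse to these points. Let $Y_i$ be the preimage of the points labeled $i$. Then $Y_1$, $Y_2$, and $Y_3$ are disjoint closed hypersurfaces. Since $M\setminus Y_i$ maps into a contractible subset of the wedge, every loop in $M\setminus Y_i$ is null-homotopic in $M$.

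Take a smooth triangulation of $M$ in which each $Y_i$ is a subcomplex and no simplex meets two of the $Y_i$. Since $m\geq 3$, we can partition $\{0,\dots,2m-1\}$ into sets $J_1$, $J_2$, and $J_3$ with at most $m-1$ elements each. For each $i$, distribute the elements of $J_i$ between the other two sets so as to obtain a partition into two sets $J^i_j\supset J_j$, $j\neq i$, with exactly $m$ elements each. We color the simplices as follows.
\begin{enumerate}
\item A simplex contained in $Y_i$ gets the color $j\neq i$ for which its dimension lies in $J^i_j$.
\item Any other simplex of dimension less than $2m$ gets the color $j$ for which its dimension lies in $J_j$.
\item A $2m$--simplex gets the color $i$ if it meets $Y_i$, and the color $1$ if it meets none of the hypersurfaces.
\end{enumerate}

Let $K_j$ be the full subcomplex of the barycentric subdivision spanned by the barycenters of the simplices of color $j$. We claim that $\dim K_j\leq m-1$. A simplex of $K_j$ corresponds to a chain of faces, all of color $j$, of some $2m$--simplex $\tau$. If $\tau$ meets $Y_i$ for some $i\neq j$, then the dimensions of these faces lie in $J^i_j$. Otherwise, they lie in $J_j\cup\{2m\}$. In both cases, the chain has at most $m$ members, which proves the claim.

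No simplex of $Y_j$ has color $j$, so $K_j$ is disjoint from $Y_j$. Consequently, the inclusion of $K_j$ lifts to $\wt M$. As $\wt M$ is $(m-1)$--connected and $\dim K_j\leq m-1$, the inclusion is null-homotopic.

The simplicial neighborhoods of $K_1$, $K_2$, and $K_3$ in the second barycentric subdivision are regular neighborhoods. They cover $M$, because every top-dimensional simplex of the second subdivision contains a vertex of the first. Lemma~\ref{lem:engulf} completes the proof.
\end{proof}

\section{The examples}\label{sec:examples}

In this section, we realize the lattices of Section~\ref{sec:lattices} by smooth manifolds and prove Theorem~\ref{thm:main}. Fix $n=2m$, with $m\geq 4$ even.

\subsection{Results from surgery theory}

We will use the following classical results.
\begin{enumerate}
\item[(W)] (Wall~\cite[Theorem~5.8 and its proof]{Wall}.) Let $Y$ be a closed, connected, oriented, smooth $(n-1)$--manifold. Any simple nonsingular quadratic form on a finitely generated free $\Z[\pi_1Y]$--module is the surgery kernel of a degree one normal map $(W;Y,Y')\to(Y\times[0,1];Y\times 0,Y\times 1)$ that is the identity on $Y$ and a homotopy equivalence on $Y'$. Here $W$ is obtained from $Y\times[0,1]$ by attaching one $m$--handle, along a null-homotopic sphere, for each basis element.
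\item[(BL)] (Browder--Levine~\cite{BL}.) A closed, connected, smooth manifold of dimension at least six, with infinite cyclic fundamental group and finitely generated higher homotopy groups, fibers smoothly over the circle with connected fiber.
\item[(KM)] (Kervaire--Milnor~\cite{KM}, with the $h$--cobordism theorem.) In each dimension $d\geq 5$, the oriented diffeomorphism classes of homotopy spheres form a finite group under connected sum. If $d$ is even, a homotopy $d$--sphere that bounds a stably parallelizable manifold is diffeomorphic to $S^d$.
\end{enumerate}

Let $N$ be the order of the group of homotopy $(n-1)$--spheres, and let $\Lambda(t)$ be the matrix of Proposition~\ref{prop:lattice}.

\begin{lemma}\label{lem:block}
There is a compact, oriented, smooth $n$--manifold $Z$ such that
\begin{enumerate}
\item $Z$ is built from one $0$--handle, one $1$--handle, eight $m$--handles, and one $(n-1)$--handle, so that $\pi_1(Z)=\langle t\rangle$;
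\item the $m$--handles give a basis of $H_m(\wt Z)$ with equivariant intersection matrix $\Lambda(t)$; and
\item $\partial Z$ is a homotopy sphere.
\end{enumerate}
\end{lemma}

\begin{proof}
The form $\Lambda(t)$ is nonsingular. Its diagonal entries are symmetric Laurent polynomials with even constant term, so it has a quadratic refinement. It is simple because the Whitehead group of $\Z$ vanishes. Apply~(W) to this form and $Y=\partial(S^1\times D^{n-1})$, and let $Z_0=(S^1\times D^{n-1})\cup_Y W$. The normal map extends by the identity to a normal map from $Z_0$ to a copy of $S^1\times D^{n-1}$. Thus, $Z_0$ is stably parallelizable.

The boundary $Y'=\partial Z_0$ is homotopy equivalent to $S^1\times S^{n-2}$. By~(BL), it fibers over the circle, and the fiber $\Sigma$ is a homotopy $(n-2)$--sphere. Since $\pi_1(Y')\to\pi_1(Z_0)$ is an isomorphism, the fibration extends to a smooth map $Z_0\to S^1$. A regular fiber of the extension is a stably parallelizable manifold bounded by $\Sigma$. By~(KM), $\Sigma$ is diffeomorphic to $S^{n-2}$.

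Let $Z$ be the result of attaching an $(n-1)$--handle to $Z_0$ along $\Sigma$. Its boundary is $\Sigma\times[0,1]$ with a disk glued to each end, which is a homotopy sphere. The last handle affects neither the fundamental group nor the middle-dimensional homology of the universal cover.
\end{proof}

\subsection{Changing the fundamental group}

\begin{proposition}\label{prop:realize}
Let $\pi$ be a free group of finite rank, and let $w\in\pi$ be nontrivial. There is a closed, connected, oriented, smooth $n$--manifold $M$ such that
\begin{enumerate}
\item $\pi_1(M)=\pi$, and $\wt M$ is $(m-1)$--connected;
\item $H_m(M)\cong\Z^{8N}$; and
\item $H_m(\wt M)$ is equivariantly isometric to the orthogonal sum of $N$ copies of $L_w$.
\end{enumerate}
\end{proposition}

\begin{proof}
The boundary connected sum of $N$ copies of $Z$ has boundary $S^{n-1}$. Cap it off with a ball, and then take the connected sum with one copy of $S^1\times S^{n-1}$ for each free generator of $\pi$. The resulting manifold $M_0$ has a handle decomposition with handles of index $0$, $1$, $m$, $n-1$, and $n$ only, of which $8N$ have index $m$. Its fundamental group is the free product of $\pi$ with the free group on $t_1,\dots,t_N$, where $t_i$ comes from the $i^{\text{th}}$ copy of $Z$.

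Choose disjoint embedded circles in $M_0$ representing the elements $t_iw^{-1}$. Their normal bundles are trivial, since $M_0$ is oriented. Let $M$ be the result of surgery on these circles.

Up to homotopy, the trace of the surgery is obtained from $M$ by attaching $(n-1)$--cells, and from $M_0$ by attaching $2$--cells along the $t_iw^{-1}$. These $2$--cells cancel the $1$--cells $t_i$. So the trace is homotopy equivalent to a graph with fundamental group $\pi$, together with cells of dimension at least $m$. This proves~(1).

Let $\widehat M_0$ be the regular cover of $M_0$ with deck group $\pi$ determined by the retraction $t_i\mapsto w$. Then $\wt M$ is obtained from $\widehat M_0$ by surgery on the lifts of the circles. Since $3\leq m\leq n-3$, surgery on circles changes neither $H_m$ nor its intersection form: both can be computed in the complement of the circles. It therefore suffices to verify~(2) and~(3) for $M_0$ and $\widehat M_0$.

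The manifold $M_0$ has no handles of index $m\pm1$. Hence its $m$--handles form a basis of $H_m(M_0)$ over $\Z$, and a basis of $H_m(\widehat M_0)$ over $\Z[\pi]$. Basis elements coming from different copies of $Z$ are represented by cycles with disjoint images in $M_0$. Those coming from the $i^{\text{th}}$ copy have intersection matrix $\Lambda(t_i)$ with $t_i$ replaced by $w$. By Proposition~\ref{prop:lattice}, this is a Gram matrix for $L_w$.
\end{proof}

Note that the middle Betti number $8N$ depends only on the dimension, and not on $\pi$ or $w$. We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose any $k\geq 4N$. Let $\pi$ be free on $a_1,b_1,\dots,a_k,b_k$, let $w=[a_1,b_1]\cdots[a_k,b_k]$, and let $M$ be the manifold given by Proposition~\ref{prop:realize}.

By Theorem~\ref{thm:cover}, $\Ball(M)\leq 3$. By Poincar\'e duality, there are two classes in $H^m(M)$ with nonzero cup product, so $M$ is not the union of two contractible open sets. Thus, $\Ball(M)=3$.

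Suppose that $\Crit(M)\leq 3$. By Theorem~\ref{thm:obstruction}, $H_m(\wt M)$ is induced from a subgroup $G$ generated by $s\leq 8N-1$ elements with linearly independent homology classes. By Proposition~\ref{prop:remember}, $G$ contains a conjugate of $w$. Lemma~\ref{lem:word} then gives $s\geq 2k\geq 8N$, a contradiction. Hence $\Crit(M)\geq 4$.

Finally, different values of $k$ give manifolds with non-isomorphic fundamental groups.
\end{proof}

\begin{remark}
The last proof uses only the three properties listed in Proposition~\ref{prop:realize}. Up to the choice of orientation, these are homotopy invariant. So the conclusion of Theorem~\ref{thm:main} also holds for every closed smooth manifold that is homotopy equivalent to one of our examples.
\end{remark}

\begin{thebibliography}{FHMT07}

\bibitem[BL66]{BL}
W.~Browder and J.~Levine, \emph{Fibering manifolds over a circle}, Comment. Math. Helv. \textbf{40} (1966), 153--160.

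\bibitem[CLOT03]{CLOT}
O.~Cornea, G.~Lupton, J.~Oprea, and D.~Tanr\'e, \emph{Lusternik--Schnirelmann category}, Mathematical Surveys and Monographs, vol.~103, American Mathematical Society, 2003.

\bibitem[Cor98]{Cornea}
O.~Cornea, \emph{Cone-decompositions and degenerate critical points}, Proc. London Math. Soc. \textbf{77} (1998), 437--461.

\bibitem[CS99]{CS}
J.~H. Conway and N.~J.~A. Sloane, \emph{Sphere packings, lattices and groups}, third ed., Springer, 1999.

\bibitem[DKR08]{DKR}
A.~Dranishnikov, M.~Katz, and Yu.~Rudyak, \emph{Small values of the Lusternik--Schnirelmann category for manifolds}, Geom. Topol. \textbf{12} (2008), 1711--1727.

\bibitem[Dra10]{Dranishnikov}
A.~Dranishnikov, \emph{The Lusternik--Schnirelmann category and the fundamental group}, Algebr. Geom. Topol. \textbf{10} (2010), 917--924.

\bibitem[FHMT07]{FHMT}
S.~Friedl, I.~Hambleton, P.~Melvin, and P.~Teichner, \emph{Non-smoothable four-manifolds with infinite cyclic fundamental group}, Int. Math. Res. Not. (2007).

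\bibitem[GG92]{GG}
J.~C. G\'omez-Larra\~naga and F.~Gonz\'alez-Acu\~na, \emph{Lusternik--Schnirelmann category of $3$--manifolds}, Topology \textbf{31} (1992), 791--800.

\bibitem[HT97]{HT}
I.~Hambleton and P.~Teichner, \emph{A non-extended hermitian form over $\Z[\Z]$}, Manuscripta Math. (1997), 435--442.

\bibitem[KM63]{KM}
M.~Kervaire and J.~Milnor, \emph{Groups of homotopy spheres: I}, Ann. of Math. \textbf{77} (1963), 504--537.

\bibitem[MH73]{MH}
J.~Milnor and D.~Husemoller, \emph{Symmetric bilinear forms}, Springer, 1973.

\bibitem[PWZ61]{PWZ}
R.~Penrose, J.~H.~C. Whitehead, and E.~C. Zeeman, \emph{Imbedding of manifolds in Euclidean space}, Ann. of Math. \textbf{73} (1961), 613--623.

\bibitem[RS72]{RS}
C.~P. Rourke and B.~J. Sanderson, \emph{Introduction to piecewise-linear topology}, Springer, 1972.

\bibitem[Sin79]{Singhof}
W.~Singhof, \emph{Minimal coverings of manifolds with balls}, Manuscripta Math. \textbf{29} (1979), 385--415.

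\bibitem[ST]{ST}
R.~Sadykov and S.~Trunov, \emph{The minimal number of critical points of a smooth function on a closed manifold and the ball category}, arXiv preprint.

\bibitem[Sta62]{Stallings}
J.~Stallings, \emph{The piecewise-linear structure of Euclidean space}, Proc. Cambridge Philos. Soc. \textbf{58} (1962), 481--488.

\bibitem[Tak68]{Takens}
F.~Takens, \emph{The minimal number of critical points of a function on a compact manifold and the Lusternik--Schnirelman category}, Invent. Math. \textbf{6} (1968), 197--244.

\bibitem[Wal99]{Wall}
C.~T.~C. Wall, \emph{Surgery on compact manifolds}, second ed., Mathematical Surveys and Monographs, vol.~69, American Mathematical Society, 1999.

\end{thebibliography}

\end{document}
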